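\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[nohead,margin=1.0in]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\Sp{\mathbb{S}^2}

\title{Power-Law Tails and Cauchy Horizon Instability for All Radiating Gravitational Perturbations of Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gravitational and electromagnetic perturbations of a rotating black hole are known to have a power-law tail and to be singular at the Cauchy horizon, provided that the initial data are generic. We remove this proviso for the Teukolsky equation of spin $\pm1,\pm2$ on every rotating subextremal Kerr spacetime. A solution with smooth compactly supported data either vanishes identically outside the black hole at late times, or obeys a polynomial lower bound and is singular at the Cauchy horizon. In the second case, no gauge makes the linearized metric H\"older continuous or $W^{1,p}$, $p>1$, up to that horizon. Except for countably many values of $a/M$, the second case holds for all nonzero data supported outside the black hole. The proofs combine a modal solution representation, a logarithmic term in the low-frequency asymptotics of each mode, and a duality argument in the interior.
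\end{abstract}

\section{Introduction}

Let $0<a<M$, let $r_-<r_+$ be the roots of $\Delta=r^2-2Mr+a^2$, and let $\delta=r_+-r_-$. We use the ingoing coordinates $(v,r,\theta,\varphi)$ of the Kerr spacetime and the time function $t=v-r$. For $s\in\{\pm1,\pm2\}$, consider the initial value problem for the Teukolsky equation
\begin{equation}\label{eqn:teuk}
\left\{\begin{aligned}
\T\psi&=0,&&\mbox{in }\{t\geq0,\ r\geq r_-\},\\
(\psi,\partial_v\psi)&=(\psi^0,\psi^1),&&\mbox{on }\{t=0,\ r\geq r_-\},
\end{aligned}\right.
\end{equation}
where $\psi^0,\psi^1$ are smooth compactly supported functions of spin weight $s$, and
\begin{align*}
\T={}&\Delta\partial_r^2+2\big((r^2+a^2)\partial_v+a\partial_\varphi\big)\partial_r+(1-s)\Delta'\partial_r+a^2\sin^2\theta\,\partial_v^2+2a\partial_v\partial_\varphi\\
&+2\big((1-2s)r-isa\cos\theta\big)\partial_v+\mathcal L_s+s(s-1),\\
\mathcal L_s={}&\frac1{\sin\theta}\partial_\theta(\sin\theta\,\partial_\theta)+\frac{(\partial_\varphi+is\cos\theta)^2}{\sin^2\theta}-s^2.
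\end{align*}
This form of the equation is regular at the event horizon $\{r=r_+\}$; see, e.g., \cite[Section 3]{Millet}. We call $\psi$ \emph{radiating} if $r$ is unbounded on its support, that is, if some part of the wave travels to infinity.

Problem \eqref{eqn:teuk} governs the gauge invariant extreme components of the Maxwell field ($s=\pm1$) and of the linearized curvature ($s=\pm2$) \cite{Teukolsky}. It is the basic linear model for the strong cosmic censorship conjecture near Kerr. Backscattering is expected to produce a tail that decays like a power of $v$ \cite{Price,BarackOri}. The blueshift then turns this tail into a singularity at the Cauchy horizon, which is reached inside the black hole as $r\to r_-$ and $v\to\infty$.

This picture has been confirmed for generic data. Ma and Zhang \cite{MaZhang} and Millet \cite{Millet} computed the leading tail, of order $v^{-2|s|-3}$, whose amplitude is given by finitely many linear functionals of the data. Sbierski \cite{Sbierski,SbierskiNote} proved blow-up at the Cauchy horizon for $s=2$, assuming lower and upper bounds on the event horizon that are known to hold generically, and Gurriaran \cite{Gurriaran} found the precise asymptotics. The recent nonlinear results \cite{LukSbierski,GurriaranNL,OpenAI} likewise assume a tail of this kind or concern Baire generic data. None of these works decides what happens to an arbitrary compactly supported perturbation. Special data do have faster tails \cite{PriceBurko}, and the Green function has been expanded to high order \cite{CKO,CKNO}. To our knowledge, however, it has remained open whether suitable data can cancel the tail to all orders, and whether a radiating perturbation can leave the Cauchy horizon regular. In this work we answer both questions in the negative.

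We show that a solution which is not radiating vanishes outside the black hole at late times (Theorem \ref{thm:dichotomy}). Every radiating solution obeys an explicit polynomial lower bound (Theorem \ref{thm:tail}) and is singular at the Cauchy horizon (Theorem \ref{thm:ch}). For linearized gravity, the metric perturbation is not H\"older continuous and not $W^{1,p}$, $p>1$, in any gauge (Theorem \ref{thm:metric}). In particular its Christoffel symbols are not square integrable, as anticipated for generic data in \cite[Section 1.2]{Sbierski}. Finally, if $a/M$ avoids a countable set, all nonzero data supported outside the black hole are radiating (Theorem \ref{thm:outside}). The argument rests on a difference in regularity at zero frequency. The data enter each mode through a meromorphic factor, while the far region contributes a logarithm that does not depend on the data. So the data can postpone the tail by a finite order, but can remove it only by making that factor vanish identically. Attributing the tail to a branch cut goes back to Leaver \cite{Leaver}, and transporting a zero-frequency singularity to the Cauchy horizon by a transmission coefficient is the method of \cite{LOSR,Sbierski}. We carry out this transport by duality, so that neither decay estimates nor mode stability are needed.

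Section \ref{sec:tail} treats the late-time tail, Section \ref{sec:ch} the Cauchy horizon, and Section \ref{sec:outside} data supported outside the black hole. Below, $\d\omega$ is the measure on $\Sp$, and a prime on a radial function is a radial derivative. The constant $C$ may change from line to line and may depend on the mode. We write $A\asymp B$ if $C^{-1}B\leq A\leq CB$.

\section{Late-time tail}\label{sec:tail}

In this section we show that every radiating solution of problem \eqref{eqn:teuk} has a power-law tail.

\subsection{Solution representation}

The level sets of $t$ are spacelike, and $\{r=r_-\}$ is a null outflow boundary. Thus problem \eqref{eqn:teuk} has a unique smooth solution, whose support is bounded in $r$ on bounded time intervals. Since $\T$ is stationary, the standard energy estimate and Sobolev embedding give $\gamma>0$ such that
\begin{equation}\label{eqn:growth}
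|\partial^k\psi|\leq Ce^{\gamma t},\quad k\leq3,\quad\mbox{in }\{t\geq0,\ r\geq r_-\}.
\end{equation}
Fix $\tau>0$ and a smooth $\chi(t)$ that vanishes near $t\leq0$ and equals $1$ for $t\geq\tau$. Choose $R_1>r_+$ such that $\psi=0$ for $t\leq\tau$, $r\geq R_1$. Then $\psi_c=\chi\psi$, extended by zero, solves $\T\psi_c=F$, with $F$ smooth and supported in $\{0\leq t\leq\tau,\ r\leq R_1\}$. For $\Re z>\gamma$ let
\[
\hat\psi(z,r,\cdot)=\int_{\mathbb R}e^{-zv}\psi_c(v,r,\cdot)\,\d v .
\]
By \eqref{eqn:growth}, $\hat\psi=O(e^{-r\Re z})$ as $r\to\infty$. From now on, ``$\Re z$ large'' means $\Re z>\gamma_1$, for a fixed sufficiently large $\gamma_1$ depending only on $\gamma,M,a,s$. We set $B=\{|z|<\gamma_1+2\}$.

On functions proportional to $e^{zv+im\varphi}$, $m\in\mathbb Z$, the equation separates, with the angular operator
\[
A_m(z)=-\mathcal L_s-a^2z^2\sin^2\theta-2iamz+2isaz\cos\theta .
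\]
It is symmetric for the bilinear form $\int_0^\pi h_1h_2\sin\theta\,\d\theta$, and self-adjoint for imaginary $z$. The eigenvalues of $A_m(0)$ are $\ell(\ell+1)$, $\ell\geq\max(|m|,|s|)$, and are simple. We first continue the eigenpairs from $z=0$ to large $\Re z$.

\begin{lemma}\label{lem:angular}
Fix $m$. For large $L\in\mathbb N$, the Riesz projection $\Pi_L(z)$ onto the eigenvalues of $A_m(z)$ with real part less than $(L+1)^2$ is holomorphic in $B$, and $\Pi_L(z)\to I$ strongly as $L\to\infty$. There is a simply connected domain $D\subset B$ containing $0$ and points with $\Re z$ large, such that $D_+=D\cap\{\Re z>0\}$ is connected and these eigenvalues are simple in $D$. The corresponding eigenpairs $(\lambda_\ell(z),S_\ell(\theta;z))$, $\ell\leq L$, can be chosen holomorphic in $D$, and
\begin{equation}\label{eqn:lambda}
\lambda_\ell(z)=\ell(\ell+1)-2iam\Big(1+\frac{s^2}{\ell(\ell+1)}\Big)z+O(z^2).
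\end{equation}
\end{lemma}
\begin{proof}
The operator $A_m(z)-A_m(0)$ is bounded uniformly in $B$, and the line $\Re\lambda=(L+1)^2$ has distance at least $L+1$ from the spectrum of $A_m(0)$. Integrating the resolvent identity along this line shows that $\Pi_L$ is holomorphic and $\|\Pi_L(z)-\Pi_L(0)\|\leq C/L$. The discriminant of $A_m(z)$ on the range of $\Pi_L(z)$ is holomorphic and nonzero at $0$, so its zeros are isolated. Let $D$ be the union of a small disc about $0$ and a thin neighborhood of an arc in the right half plane that avoids them. Holomorphic eigenpairs exist by \cite[Chapters II and VII]{Kato}. Formula \eqref{eqn:lambda} is first-order perturbation theory, since $\cos\theta$ has mean $-ms/(\ell(\ell+1))$ in the spin-weighted spherical harmonic with indices $(\ell,m)$; see \cite{PressTeukolsky}.
\end{proof}

Fix a mode $(\ell,m)$ and let $g(z,r)=\int_{\Sp}\hat\psi\,S_\ell e^{-im\varphi}\,\d\omega$. Define $F_{\ell m}(z,r)$ from $F$ in the same way; it is holomorphic in $z\in D$. For $z\in D$ with $\Re z$ large,
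\begin{equation}\label{eqn:radial}
Pg:=\Delta g''+Qg'+Vg=F_{\ell m},
\end{equation}
where $\lambda=\lambda_\ell(z)$ and
\[
K=(r^2+a^2)z+iam,\qquad Q=(1-s)\Delta'+2K,\qquad V=2(1-2s)zr+s(s-1)-\lambda .
\]
The characteristic exponents of $P$ are $0,-\nu_+$ at $r_+$ and $0,\nu_-$ at $r_-$, with
\[
\nu_\pm=\mp s+\frac{4Mr_\pm z+2iam}{\delta}.
\]
Let $f(z,r)$ be the Frobenius solution of $Pf=0$ that is analytic at $r_+$ and has $f(z,r_+)=1/\Gamma(1+\nu_+)$. With this normalization, $f$ is entire in $(z,\lambda)$. At $z=0$ the equation is hypergeometric, and
\begin{equation}\label{eqn:f0}
f(0,r)=\frac{1}{\Gamma(1+\nu_+)}\,{}_2F_1\Big(-\ell-s,\ell+1-s;1+\nu_+;\frac{r_+-r}{\delta}\Big)
\end{equation}
is a polynomial of exact degree $\ell+s$. (If $1+\nu_+$ is a pole of $\Gamma$, the right side is understood as a limit.)

We also need a particular solution of \eqref{eqn:radial}. Let $w=|\Delta|^{-s}\exp(2\int K/\Delta\,\d r)$, so that $(w\Delta)'=wQ$ and $w$ behaves like $|r-r_+|^{\nu_+}$ at $r_+$. Fix an integer $J\geq1$ with $J+\Re\nu_+>0$ in $B$. Matching Taylor coefficients gives a polynomial $g_1$ in $r-r_+$, vanishing at $r_+$, such that $F_{\ell m}-Pg_1=O(|r-r_+|^J)$. Its coefficients are meromorphic in $D$, with at most simple poles, located where $\nu_+$ is a negative integer. The Volterra equation
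\[
g_2(r)=\int_{r_+}^r\frac1{w\Delta}\int_{r_+}^{r'}w\,(F_{\ell m}-Pg_1-Vg_2)\,\d r''\,\d r'
\]
is solved by a locally uniformly convergent Neumann series in the class $O(|r-r_+|^{J+1})$. Then $g_0=g_1+g_2$ solves \eqref{eqn:radial} for $r>r_-$ and is meromorphic in $z\in D$.

When $\Re z$ is large, the solutions of $Ph=0$ that are continuous at $r_+$ are the multiples of $f$. Therefore
\begin{equation}\label{eqn:rep}
g(z,r)=g_0(z,r)+c(z)f(z,r),\quad r>r_-,
\end{equation}
for some coefficient $c(z)$. The dependence on the data is measured by the Wronskian
\[
N_{\ell m}(z)=w\Delta\,(g_0'f-g_0f'),\quad r\geq R_1,
\]
which is independent of $r$ and meromorphic in $D$, with at most a simple pole at $0$. If $F$ vanishes near $r=r_+$, then simply $N_{\ell m}=\int_{r_+}^\infty wfF_{\ell m}\,\d r$. Whenever $N_{\ell m}\not\equiv0$, we define
\begin{equation}\label{eqn:n}
n_{\ell m}=2\ell+2+\operatorname{ord}_{z=0}N_{\ell m}.
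\end{equation}

\subsection{Low-frequency asymptotics}

The coefficient $c(z)$ is fixed by the decay of $g$ at infinity. If $Ph=0$ for large $r$, then $Y_h=(w\Delta)^{1/2}h$ solves $Y''=\mathcal VY$, where $\mathcal V=(Q/2\Delta)^2+(Q/2\Delta)'-V/\Delta$. With $\eta=s+2Mz$, expansion in powers of $r-M$ gives
\[
\mathcal V=z^2+\frac{2\eta z}{r-M}+\frac{\lambda+2iamz+8M^2z^2}{(r-M)^2}+\frac{-2isam+O(z)}{(r-M)^3}+O(|r|^{-4}).
\]
We introduce the complex shift $y=r-M+isam/(\ell(\ell+1))$. It cancels the constant in the third-order coefficient and, by \eqref{eqn:lambda}, also the term linear in $z$ in the second-order coefficient. Thus, for large complex $y$ and small complex $z$,
\begin{equation}\label{eqn:coulomb}
\mathcal V=z^2+\frac{2\eta z}{y}+\frac{\ell(\ell+1)}{y^2}+\mathcal E(y,z),\qquad|\mathcal E|\leq C\big(|z|^2|y|^{-2}+|y|^{-4}\big),
\end{equation}
with $\mathcal E$ holomorphic. For $\Re z>0$, the equation $Y''=\mathcal VY$ has a recessive solution $Y\sim e^{-zy}y^{-\eta}$, holomorphic in the parameters, and all solutions independent of it grow exponentially \cite[Chapter 7]{Olver}. Let $\mu(z)$ be its logarithmic derivative at a large real point $y=R$. This function does not depend on the data, and the following lemma shows that it contains a logarithm.

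\begin{lemma}\label{lem:mu}
For every sufficiently large $R$, there is a polynomial $p$ such that, for small $z>0$,
\[
|R\mu(z)+\ell|\leq\tfrac19\quad\mbox{and}\quad|\mu(z)-p(z)|\asymp z^{2\ell+2}\log(1/z).
\]
\end{lemma}
\begin{proof}
We continue $\mu$ to a slit disc and compute its jump across the slit.

\emph{Step 1: continuation.} In the variable $\xi=zy$, the equation reads
\[
U_{\xi\xi}=\Big(1+\frac{2\eta}{\xi}+\frac{\ell(\ell+1)}{\xi^2}+z^{-2}\mathcal E(\xi/z,z)\Big)U .
\]
The last term is holomorphic for $|\xi|>C|z|$ and bounded by $C|z|^2(|\xi|^{-2}+|\xi|^{-4})$. Without it, the recessive solution is the Whittaker function $W(\xi)=W_{-\eta,\ell+1/2}(2\xi)$. Volterra iteration on $[1,\infty)$ gives a solution $U(\xi,z)$, holomorphic for $z$ in a full disc about $0$, with $U/W\to1$ as $\xi\to+\infty$. Continuing it in $\xi$, we get
\begin{equation}\label{eqn:UW}
U=W+O(z^2),\qquad U_\xi=W_\xi+O(z^2),
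\end{equation}
on compact subsets of the Riemann surface of $\log\xi$. Now $Y(y,z)=U(zy,z)$ continues a multiple of the recessive solution to $0<|z|\leq\varepsilon$, $|\arg z|\leq\pi$.

\emph{Step 2: size at $y=R$.} As $\xi\to0$, we have $W\sim2^{-\ell}\Gamma(2\ell+1)\Gamma(\ell+1+\eta)^{-1}\xi^{-\ell}$, and this relation can be differentiated \cite[Section 13.14]{DLMF}. Let $c_0\neq0$ be the value of the constant at $\eta=s$, and set
\[
Z(y)=c_0^{-1}(zy)^\ell Y(y,z),\qquad y_1=\rho/|z|.
\]
By \eqref{eqn:UW}, $|Z(y_1)-1|+|y_1Z'(y_1)|$ is as small as we wish, uniformly in $\arg z$, if first $\rho>0$ and then $\varepsilon$ are small. Moreover $(y^{-2\ell}Z')'=y^{-2\ell}eZ$, where $e=z^2+2\eta z/y+\mathcal E$. Two integrations give, for $R\leq y\leq y_1$,
\[
|Z(y)-Z(y_1)|+|yZ'(y)|\leq2|y_1Z'(y_1)|+2\int_y^{y_1}y'|e(y')||Z(y')|\,\d y',
\]
and by \eqref{eqn:coulomb},
\[
\int_R^{y_1}y|e|\,\d y\leq C\big(R^{-2}+\rho+|z|^2\log(1/|z|)\big).
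\]
Choosing $R$ large, then $\rho$ small, then $\varepsilon$ small, we obtain from Gronwall's inequality
\begin{equation}\label{eqn:Z}
|Z(R)-1|+|RZ'(R)|\leq\tfrac1{10},\qquad0<|z|\leq\varepsilon,\ |\arg z|\leq\pi.
\end{equation}
Hence $\mu=-\ell/R+Z'(R)/Z(R)$ is holomorphic and bounded on the slit disc, and the first assertion holds.

\emph{Step 3: the jump.} For $0<\sigma\leq\varepsilon$, the functions $Y_\pm=Y(\cdot,\sigma e^{\pm i\pi})$ solve the same equation, with $z=-\sigma$. The connection formulas between $W_{\kappa,\beta}$ and $M_{\kappa,\pm\beta}$ \cite[Section 13.14]{DLMF} show that the Wronskian in $X$ of $W_{\kappa,\beta}(Xe^{i\pi})$ and $W_{\kappa,\beta}(Xe^{-i\pi})$ equals
\[
\frac{2\pi i}{\Gamma(\frac12-\beta-\kappa)\,\Gamma(\frac12+\beta-\kappa)},
\]
first for $2\beta\notin\mathbb Z$, and then for all $\beta$ by continuity. We evaluate the Wronskian of $Y_\pm$ at $y=1/\sigma$ and use \eqref{eqn:UW}, with $\eta=s-2M\sigma$:
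\[
Y_+Y_-'-Y_+'Y_-=2\sigma\Big(\frac{2\pi i}{\Gamma(\eta-\ell)\Gamma(\eta+\ell+1)}+O(\sigma^2)\Big)
=-8\pi iM(-1)^{\ell-s}\frac{(\ell-s)!}{(\ell+s)!}\,\sigma^2+O(\sigma^3).
\]
The jump of $\mu$ is minus this quantity divided by $Y_+(R)Y_-(R)=c_0^2(\sigma R)^{-2\ell}Z_+(R)Z_-(R)$. By \eqref{eqn:Z}, after decreasing $\varepsilon$, there is a constant $c_1\neq0$ such that
\begin{equation}\label{eqn:jump}
\mu(\sigma e^{i\pi})-\mu(\sigma e^{-i\pi})=\sigma^{2\ell+2}\Theta(\sigma),\qquad|\Theta(\sigma)-c_1|\leq|c_1|/2 .
\end{equation}

\emph{Step 4: the logarithm.} Cauchy's formula on the slit disc gives, with $\mu_0$ holomorphic near $0$,
\[
\mu(z)=\mu_0(z)-\frac1{2\pi i}\int_0^\varepsilon\frac{\sigma^{2\ell+2}\Theta(\sigma)}{\sigma+z}\,\d\sigma .
\]
The expression $(\sigma^{2\ell+2}-z^{2\ell+2})/(\sigma+z)$ is a polynomial. So for some polynomial $p$,
\[
\mu(z)=p(z)-\frac{z^{2\ell+2}}{2\pi i}\int_0^\varepsilon\frac{\Theta(\sigma)}{\sigma+z}\,\d\sigma+O(z^{2\ell+2}).
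\]
By \eqref{eqn:jump}, the modulus of the last integral is $\asymp\log(1/z)$.
\end{proof}

The logarithm passes from $\mu$ to $c$, multiplied by $N_{\ell m}$.

\begin{lemma}\label{lem:c}
The coefficient $c$ in \eqref{eqn:rep} extends meromorphically to $D_+$, and the following hold.
\begin{itemize}
\item[{\rm(i)}] If $N_{\ell m}\not\equiv0$, there is no function $\tilde c$, meromorphic near $0$, with $c(z)-\tilde c(z)=O(z^{n_{\ell m}})$ as $z\to0^+$.
\item[{\rm(ii)}] If $N_{\ell m}\equiv0$, then $g(z,r)=0$ for $r\geq R_1$ and $z\in D$ with $\Re z$ large.
\end{itemize}
\end{lemma}
\begin{proof}
For $r\geq R_1$, both $f$ and $g_0$ solve the homogeneous equation, so they continue analytically to $\Re r>R_1$. Since $\hat\psi=O(e^{-r\Re z})$, the function $Y_g$ is recessive. Thus \eqref{eqn:rep} gives, with $Y_0=Y_{g_0}$ and all functions evaluated at $y=R$,
\begin{equation}\label{eqn:mobius}
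c=-\frac{Y_0'-\mu Y_0}{Y_f'-\mu Y_f}.
\end{equation}
By \eqref{eqn:f0}, at $z=0$ the function $Y_f$ is a nonzero multiple of $y^{\ell+1}(1+O(y^{-1}))$. So for large $R$, the number $RY_f'/Y_f$ is close to $\ell+1$. By Lemma \ref{lem:mu}, the denominator in \eqref{eqn:mobius} then has modulus $\asymp1$ for small $z>0$. In particular it does not vanish identically, and \eqref{eqn:mobius} defines the extension to $D_+$.

Let $c_*$ be given by \eqref{eqn:mobius} with $p$ in place of $\mu$. It is meromorphic near $0$. Since $Y_0'Y_f-Y_0Y_f'=N_{\ell m}$,
\[
c-c_*=-\frac{(\mu-p)\,N_{\ell m}}{(Y_f'-\mu Y_f)(Y_f'-pY_f)} .
\]
If $N_{\ell m}\not\equiv0$, this has modulus $\asymp z^{n_{\ell m}}\log(1/z)$ as $z\to0^+$. A function $\tilde c$ as in (i) would therefore satisfy $|\tilde c-c_*|\asymp z^{n_{\ell m}}\log(1/z)$, which is impossible for a meromorphic function.

If $N_{\ell m}\equiv0$, then for $r\geq R_1$ the function $g_0$, and hence $g$, is a multiple of $f$. But $Y_g$ is recessive, whereas $Y_f$ is recessive only for isolated $z\in D_+$. This proves (ii).
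\end{proof}

\subsection{Uniqueness and lower bounds}

We can now characterize the solutions that are not radiating.

\begin{theorem}\label{thm:dichotomy}
For a solution $\psi$ of problem \eqref{eqn:teuk}, the following are equivalent:
\begin{itemize}
\item[{\rm(a)}] $N_{\ell m}\equiv0$ for all $(\ell,m)$;
\item[{\rm(b)}] $\psi$ is not radiating;
\item[{\rm(c)}] there is $v_0$ such that $\psi=0$ in $\{v\geq v_0,\ r\geq r_+\}$.
\end{itemize}
\end{theorem}
\begin{proof}
Assume (a), fix $r\geq R_1$, and let $\hat\psi_m$ be the $m$th azimuthal component of $\hat\psi$. By Lemma \ref{lem:c}(ii) and the symmetry of $A_m(z)$, we have $\Pi_L(z)\hat\psi_m(z,r)=0$ on an open subset of $B\cap\{\Re z>\gamma_1\}$, and hence on all of this set. Letting $L\to\infty$ gives $\hat\psi_m(z,r)=0$. So $\psi=0$ for $r\geq R_1$, which is (b).

Assume (b), and choose $R_2>r_+$ with $\psi=0$ for $r>R_2-1$. Fix $\bar v>R_2$ and $\bar r\in(r_+,R_2)$. Take $\beta\in C_c^\infty(R_2,\infty)$ with $0\leq\beta\leq1$, $\beta(\bar v)=1$ and $\beta'\geq-\varepsilon$. Consider the hypersurfaces
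\[
\{r=R_2-\sigma\beta(v)\},\qquad0\leq\sigma\leq R_2-\bar r .
\]
They agree with $\{r=R_2\}$ outside a compact subset of $\{t>0\}$. The principal symbol of $\T$ on their conormal is
\[
\Delta+2(r^2+a^2)\sigma\beta'+a^2\sin^2\theta\,(\sigma\beta')^2,
\]
which is positive for small $\varepsilon$, because $r\geq\bar r>r_+$. The coefficients of $\T$ are analytic. By Holmgren's theorem \cite[Theorem 8.6.5]{Hormander}, there is no first value of $\sigma$ at which the hypersurface meets the support of $\psi$. Thus $\psi(\bar v,\bar r,\cdot)=0$, and (c) follows by continuity.

Assume (c). Then $g(z,r)$ is holomorphic in $D$ for each $r\geq r_+$. By \eqref{eqn:rep}, $c$ is meromorphic near $0$, and Lemma \ref{lem:c}(i) yields (a).
\end{proof}

In the opposite case, any mode with $N_{\ell m}\not\equiv0$ gives a lower bound.

\begin{theorem}\label{thm:tail}
Let $\psi$ be radiating. Choose $(\ell,m)$ with $N_{\ell m}\not\equiv0$, and let $n=n_{\ell m}$. Then
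\[
\int_{r_0}^\infty v^{n}\|\psi(v,r_0,\cdot)\|_{L^1(\Sp)}\,\d v=\infty
\]
for all $r_0>r_-$ other than the at most $\ell+s$ zeros of the polynomial \eqref{eqn:f0}. On the event horizon $r_0=r_+$, the same always holds with $n+1$ in place of $n$.
\end{theorem}
\begin{proof}
Suppose that the integral with the weight $v^q$ is finite. Then $g(z,r_0)$ is holomorphic in $D_+$, and of class $C^q$ on $[0,\varepsilon)$. So it equals a polynomial plus $O(z^q)$ as $z\to0^+$. Identity \eqref{eqn:rep} at $r_0$ persists in $D_+$ by analytic continuation. If $f(0,r_0)\neq0$, it shows that $c$ equals a meromorphic function plus $O(z^q)$, which contradicts Lemma \ref{lem:c}(i) for $q=n$. At $r_0=r_+$, the function $f=1/\Gamma(1+\nu_+)$ has at most a simple zero at $z=0$, so $q=n+1$ gives the same contradiction.
\end{proof}

\begin{remark}
If $\ell=|s|$ and $N_{\ell m}$ has order zero, then $n=2|s|+2$. This matches the generic rate $v^{-2|s|-3}$ of \cite{MaZhang,Millet}. Special data can only increase the order of $N_{\ell m}$ or move the tail to another mode. The mass is essential, since the constant $c_1$ in \eqref{eqn:jump} is proportional to $M$.
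\end{remark}

Combining the two theorems gives a uniqueness statement at timelike infinity.

\begin{corollary}\label{cor:uniq}
If $\|\psi(v,r_+,\cdot)\|_{L^1(\Sp)}=O(v^{-k})$ for every $k$, then $\psi$ vanishes identically outside the black hole for all large $v$.
\end{corollary}

\section{Cauchy horizon instability}\label{sec:ch}

In this section we carry the singularity of $c(z)$ to the Cauchy horizon. For $r_-<r<r_+$, define the outgoing coordinates $(u,r,\theta,\tilde\varphi)$ by
\[
u=v-2r_*,\qquad\tilde\varphi=\varphi-2r_\sharp,\qquad r_*'=(r^2+a^2)/\Delta,\qquad r_\sharp'=a/\Delta .
\]
The metric extends analytically in these coordinates to the Cauchy horizon $\{x=0\}$, where $x=r-r_-$. Note that $r_*\to+\infty$ as $x\to0^+$. The Teukolsky scalar in a frame that is regular there is $\Psi=\Delta^{-s}\psi$; see, e.g., \cite[Section 1.2]{Gurriaran}. We fix any $u_0<u_1$ and study $\Psi$ in
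\[
\U=\{u_0<u<u_1,\ r_-<r<r_1\}\times\Sp,\qquad\d\U=\d u\,\d r\,\d\omega .
\]
Here $r_1$ is any radius so close to $r_-$ that $r_1<r_+$, $r_1-r_-<e^{-1}$, and $t\geq\tau$ for $u\geq u_0$, $r\leq r_1$.

Let $P^tb=(\Delta b)''-(Qb)'+Vb$, whose exponents at $r_-$ are $0$ and $-\nu_-$. Let $b(z,r)$ be the Frobenius solution of $P^tb=0$ with $b(z,r_-)=1/\Gamma(1+\nu_-)$. It is entire in $(z,\lambda)$. The bracket
\[
\{h,b\}=\Delta(h'b-hb')+(Q-\Delta')hb
\]
satisfies $\{h,b\}'=bPh$. Hence $T(z)=\{f,b\}$ is constant in $r\in(r_-,r_+)$ and holomorphic in $D$. It plays the role of a transmission coefficient, and we need its order at $0$ for every mode.

\begin{lemma}\label{lem:T}
If $m\neq0$, then $T(0)\neq0$. If $m=0$, then $T(0)=0$ and $T'(0)=(-1)^\ell4M^2$.
\end{lemma}
\begin{proof}
Since $r^2+a^2=\Delta+2Mr$, the operator $P$ is the member $\epsilon=z$ of the family
\[
\Delta\partial_r^2+\big((1-s)\Delta'+4Mzr+2iam\big)\partial_r+2(1-2s)Mz+s(s-1)-\lambda+\epsilon\big(2\Delta\partial_r+(1-2s)\Delta'\big).
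\]
The exponents at $r_\pm$ do not depend on $\epsilon$, and the same construction defines an entire function $T(z,\epsilon,\lambda)$. For $\epsilon=0$ the equation is hypergeometric in $(r_+-r)/\delta$, with parameters $\frac12-s+2Mz\pm\vartheta$ and $1+\nu_+$, where $\vartheta^2=\lambda+\frac14+4M^2z^2$. If $\Re\nu_->0$, letting $r\to r_-$ in the bracket gives $T=\delta f(z,r_-)/\Gamma(\nu_-)$. Gauss's summation formula and analytic continuation then yield
\begin{equation}\label{eqn:T}
T(z,0,\lambda)=\frac{\delta}{\Gamma(\frac12+\kappa+\vartheta)\,\Gamma(\frac12+\kappa-\vartheta)},\qquad\kappa=\frac{4M^2z+2iam}{\delta}.
\end{equation}
At $z=0$ and $\lambda=\ell(\ell+1)$ we have $\vartheta=\ell+\frac12$. If $m\neq0$, then $\kappa$ is not real, so $T(0)\neq0$.

Let $m=0$. At the point $(0,0,\ell(\ell+1))$, formula \eqref{eqn:T} gives $T=0$, $\partial_zT=(-1)^\ell4M^2$ and $\partial_\lambda T\neq0$. Since $\lambda_\ell'(0)=0$ by \eqref{eqn:lambda}, it remains to show that $\partial_\epsilon T=0$.

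At this point $f$ is nontrivial by \eqref{eqn:f0}. So is $b$, because $P^t$ coincides there with $P$ for the spin $-s$, and the operator is invariant under $r\mapsto2M-r$. Both remain nontrivial for $z=0$ and nearby $(\epsilon,\lambda)$. For these parameters, $f$ has the exponent $\max(s,0)$ at $r_+$, and $|\Delta|^se^{-2\epsilon r}b$ solves the same equation with the exponent $\max(s,0)$ at $r_-$. Therefore $T(0,\epsilon,\lambda)=0$ if and only if some nontrivial solution is $O(|\Delta|^{\max(s,0)})$ on $(r_-,r_+)$. The reflection $r\mapsto2M-r$ preserves this property and replaces $\epsilon$ by $-\epsilon$. So the zero set is locally the graph of an even function $\lambda(\epsilon)$, and $\partial_\epsilon T=0$.
\end{proof}

Next we express $Tc$, up to a meromorphic function, by the values of $\Psi$ in $\U$.

\begin{lemma}\label{lem:dual}
There is a function $H(z;u,r,\theta,\tilde\varphi)$ of spin weight $-s$, smooth on $\overline\U$, holomorphic in $z\in D$ and vanishing near $u=u_0,u_1$, with the following property. For $z\in D$ with $\Re z$ large, let
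\[
I(z)=\int_\U x^{\nu_--1}\,\Psi H\,\d\U .
\]
Then $Tc+I$ is the restriction of a function meromorphic in $D$.
\end{lemma}
\begin{proof}
Let $\T^t$ be the transpose of $\T$ for the measure $\d v\,\d r\,\d\omega$. The function $\Xi=e^{-zv-im\varphi}S_\ell\,b$ solves $\T^t\Xi=0$. Take a smooth $\zeta(u)$ equal to $0$ near $u\leq u_0$ and to $1$ near $u\geq u_1$. We apply Green's formula to $\psi_c$ and $\zeta\Xi$ in $\{r_-+\varepsilon<r<r_1\}$, noting that $\psi_c=\psi$ on the support of $\zeta$ there. The flux through a level set of $r$ is
\[
\mathcal F(\psi,\Xi)=\int\Big(\Delta(\Xi\partial_r\psi-\psi\partial_r\Xi)-s\Delta'\psi\,\Xi+2\Xi\big((r^2+a^2)\partial_v+a\partial_\varphi\big)\psi\Big)\d v\,\d\omega .
\]
By \eqref{eqn:growth}, all integrals converge for $\Re z$ large. On the support of $\zeta$ we have $v\geq u_0+2r_*$, and $\Delta\partial_r\zeta$ is bounded. So the flux at $r=r_-+\varepsilon$ tends to zero with $\varepsilon$, and
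\[
-\int_\U\psi\,[\T^t,\zeta]\Xi\,\d\U=\big(\mathcal F(\psi_c,\Xi)-\mathcal F(\psi_c,(1-\zeta)\Xi)\big)\big|_{r=r_1}.
\]
The first term on the right is $\{g,b\}(r_1)=\{g_0,b\}(r_1)+cT$, by \eqref{eqn:rep}. The second is an integral over a bounded range of $v$, and so is holomorphic in $D$.

It remains to identify the left side. In the outgoing coordinates,
\[
e^{-zv-im\varphi}=e^{-zu-im\tilde\varphi}\exp\Big(-2\int K/\Delta\,\d r\Big),
\]
so $\Xi$ is $x^{\nu_--s}$ times a function smooth up to $x=0$. In the same coordinates, the second-order coefficients of $\T^t$ are smooth, and the first-order coefficients have at most a simple pole at $x=0$. Hence $[\T^t,\zeta]\Xi$ is $x^{\nu_--s-1}$ times a smooth function. Since $\psi=\Delta^s\Psi$, the assertion follows.
\end{proof}

We can now prove the instability. In the rest of this section, $\partial_r$ is the outgoing coordinate vector field, which is transversal to the Cauchy horizon.

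\begin{theorem}\label{thm:ch}
Let $\psi$ be radiating, and choose $(\ell,m)$ with $N_{\ell m}\not\equiv0$. Let $q=n_{\ell m}$ if $m\neq0$, and $q=n_{\ell m}+2$ if $m=0$. Then
\begin{align}
\int_\U x^{s-1}|\log x|^q\,|\Psi|\,\d\U&=\infty,&&\mbox{if }s>0,\label{eqn:blow}\\
\int_\U|\log x|^q\sum_{i=0}^{|s|+1}|\partial_r^i\Psi|\,\d\U&=\infty,&&\mbox{if }s<0.\label{eqn:blow2}
\end{align}
\end{theorem}
\begin{proof}
Suppose that $s>0$ and the integral \eqref{eqn:blow} is finite. For $\Re z\geq0$ we have $|x^{\nu_--1}|\leq x^{s-1}$, and each derivative in $z$ costs at most a factor $C|\log x|$. Thus $I$ extends holomorphically to $D_+$ and equals a polynomial plus $O(z^q)$ as $z\to0^+$. By Lemmas \ref{lem:dual} and \ref{lem:T}, $c$ equals a meromorphic function plus $O(z^{n_{\ell m}})$. This contradicts Lemma \ref{lem:c}(i).

Suppose that $s<0$ and the integral \eqref{eqn:blow2} is finite, and put $j=1-s$. By \eqref{eqn:growth}, $\partial_r^i\Psi=O(x^{-C})$ in $\U$ for $i\leq j$. So for $\Re z$ large, $j$ integrations by parts produce no terms at $x=0$, and
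\[
\nu_-(\nu_-+1)\cdots(\nu_-+j-1)\,I(z)=(-1)^j\int_\U x^{\nu_-+j-1}\partial_r^j(\Psi H)\,\d\U+I_0(z),
\]
where the terms $I_0$ from $r=r_1$ are holomorphic in $D$. Since $\Re(\nu_-+j-1)\geq0$ for $\Re z\geq0$, the right side is holomorphic in $D_+$ and equals a polynomial plus $O(z^q)$. At $z=0$, the product on the left is nonzero if $m\neq0$, and has a simple zero if $m=0$. We conclude as before.
\end{proof}

For $s=1$, \eqref{eqn:blow} shows that the Maxwell field is not in $L^p(\U)$ for any $p>1$. For $s=2$, the same duality reaches the metric itself. Recall from \cite{Teukolsky} that a solution $h$ of the linearized vacuum equations gives a solution $\psi=\Delta^2\Psi$ of the Teukolsky equation through
\begin{equation}\label{eqn:Dh}
\Psi=\dot R[h](\mathbf l,\mathbf m,\mathbf l,\mathbf m).
\end{equation}
Here $\dot R$ is the linearized curvature and $\mathbf l,\mathbf m$ belong to the Kinnersley tetrad, which is smooth in the outgoing coordinates. The right side of \eqref{eqn:Dh} is unchanged when a Lie derivative of the Kerr metric is added to $h$. We measure $h$ by its components in the outgoing coordinates, using regular charts on $\Sp$.

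\begin{theorem}\label{thm:metric}
Let $s=2$, and let $\psi$ be radiating, with $N_{\ell m}\not\equiv0$. Let $h$ be any symmetric two-tensor that is smooth in $\overline\U\cap\{x>0\}$ and satisfies \eqref{eqn:Dh}. Then for every integrable tensor $h_0(u,\theta,\tilde\varphi)$,
\begin{equation}\label{eqn:metric}
\int_\U x^{-1}|\log x|^{n_{\ell m}+1}\,|h-h_0|\,\d\U=\infty .
\end{equation}
In particular, $h\notin C^{0,\varepsilon}(\overline\U)$ for every $\varepsilon>0$, and $h\notin W^{1,p}(\U)$ for every $p>1$.
\end{theorem}
\begin{proof}
Suppose that the integral is finite, so that $h\in L^1(\U)$. The right side of \eqref{eqn:Dh} is a second-order operator applied to $h$, with coefficients smooth on $\overline\U$. We insert it into $I(z)$ and integrate by parts twice. To justify this at $x=0$, we use a cutoff at scale $\varepsilon$; the resulting errors are $O(\varepsilon^{\Re\nu_--3}\|h\|_{L^1})$ and tend to zero for $\Re z$ large. We obtain
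\[
I(z)=\int_\U x^{\nu_--3}\,h_0\cdot\tilde H\,\d\U+\int_\U x^{\nu_--3}(h-h_0)\cdot\tilde H\,\d\U+I_0(z),
\]
with $\tilde H$ smooth on $\overline\U$, and with $\tilde H$ and $I_0$ holomorphic in $D$. Taylor expansion of $\tilde H$ in $x$ shows that the first integral extends meromorphically to $D$. Since $\Re(\nu_--3)=-1+4Mr_-\Re z/\delta$, the second is holomorphic in $D_+$ and equals a polynomial plus $O(z^{n_{\ell m}+1})$ as $z\to0^+$. By Lemmas \ref{lem:dual} and \ref{lem:T}, this contradicts Lemma \ref{lem:c}(i), and \eqref{eqn:metric} follows.

If $h$ were H\"older continuous or in $W^{1,p}$, its trace $h_0$ at $x=0$ would satisfy $\int|h-h_0|\,\d u\,\d\omega\leq Cx^\varepsilon$ for some $\varepsilon>0$. The integral \eqref{eqn:metric} would then be finite.
\end{proof}

\begin{remark}
No condition is imposed on the gauge vector field as $x\to0$. The linearized Christoffel symbols determine $\nabla h$ algebraically, so the case $p=2$ says that $h$ and these symbols are never both square integrable in $\U$. This is the linearized form of Christodoulou's formulation of strong cosmic censorship. The result concerns every neighborhood of each sphere $\{u=\mathrm{const}\}$ of the Cauchy horizon. We do not localize the singularity on that sphere.
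\end{remark}

\section{Data supported outside the black hole}\label{sec:outside}

Nonzero solutions that are not radiating do exist, for instance those with data supported in $\{r<r_+\}$. In this section we rule them out for data supported in $\{r>r_+\}$. We use the Taylor expansion at the event horizon at the frequencies where its recursion degenerates. The determinant below is of the type used in the study of pole skipping \cite{BlakeDavisonVegh}.

Suppose that $\phi(r,\theta)\sim\sum_{j\geq0}\phi_j(\theta)(r-r_+)^j$ solves $P\phi=0$, with the operator $A_m(z)$ in place of $\lambda$. With $\phi_{-1}=0$, its coefficients satisfy
\begin{equation}\label{eqn:rec}
\delta(j+1)(j+1+\nu_+)\phi_{j+1}+d_j\phi_j+2z(j-2s)\phi_{j-1}=A_m(z)\phi_j,
\end{equation}
where $d_j=(j-s)(j-s+1)+2r_+z(2j+1-2s)$. For an integer $k>|s|$, we have $\nu_+=-k$ at
\[
z_k=\frac{(s-k)\delta-2iam}{4Mr_+}.
\]
At $z=z_k$, the equations with $0\leq j<k$ do not involve $\phi_k$. Their left side defines a tridiagonal $k\times k$ matrix $J_k$ acting on $(\phi_0,\dots,\phi_{k-1})$. Let $p_k$ be its characteristic polynomial. Since $J_k$ has scalar entries, it commutes with $A_m(z_k)$, and the Cayley--Hamilton theorem gives
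\begin{equation}\label{eqn:CH}
p_k(A_m(z_k))\phi_0=0 .
\end{equation}

\begin{lemma}\label{lem:skip}
Fix $m$ and $k>|s|$. For all but finitely many $a/M\in(0,1)$, the spectra of $J_k$ and $A_m(z_k)$ are disjoint.
\end{lemma}
\begin{proof}
Fix $M$, and write $a=M\cos\alpha$ and $\delta=2M\sin\alpha$. Then $J_k$ and $A_m(z_k)$ are analytic in $\alpha\in[0,\pi/2]$. For large $L$, the spectra meet if and only if the determinant of $p_k(A_m(z_k))$ on the range of $\Pi_L(z_k)$ vanishes. This determinant is analytic on the closed interval, so it suffices to find one $\alpha$ for which the spectra are disjoint.

If $m\neq0$, take $\alpha=0$. Then $z_k=-im/(2M)$, so $A_m(z_k)$ is self-adjoint. The matrix $J_k$ is triangular, and its diagonal entries have the imaginary parts $-m(2j+1-2s)\neq0$.

If $m=0$, take $\alpha$ small and positive. Then $z_k=O(\delta)$, and $\lambda_\ell(z_k)=\ell(\ell+1)+O(\delta^2)$ by \eqref{eqn:lambda}. The products of opposite off-diagonal entries of $J_k$ are $O(\delta^2)$. At $\delta=0$, the entry $d_j$ equals $\ell(\ell+1)$, with $\ell\geq|s|$, only for $j=\ell+s$. So if $\ell(\ell+1)$ is an eigenvalue of $J_k$ at $\delta=0$, it is simple, and it moves to
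\[
\ell(\ell+1)+\frac{(s-k)(2\ell+1)}{2M}\,\delta+O(\delta^2).
\]
This differs from $\lambda_\ell(z_k)$ for small $\delta>0$. All other pairs of eigenvalues are already distinct at $\delta=0$.
\end{proof}

Let $\mathcal X\subset(0,1)$ be the countable set of all exceptional values in Lemma \ref{lem:skip}, for all $s$, $m$ and $k$.

\begin{theorem}\label{thm:outside}
Let $a/M\notin\mathcal X$. If the data in problem \eqref{eqn:teuk} are nonzero and supported in $\{r>r_+\}$, then $\psi$ is radiating.
\end{theorem}
\begin{proof}
Choose $\tau$ so small that $\psi$ vanishes near $r=r_+$ for $t\leq\tau$. Then $F=0$ and $\psi_c=\psi$ near the event horizon. Suppose that $\psi$ is not radiating. By Theorem \ref{thm:dichotomy}, $\psi=0$ for $v\geq v_0$ and $r\geq r_+$. Hence for $r\geq r_+$, the function $\hat\psi_m(z,r,\cdot)$ is entire in $z$ and smooth in $r$, and its Taylor coefficients at $r_+$ satisfy \eqref{eqn:rec}. By \eqref{eqn:CH} and Lemma \ref{lem:skip},
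\[
\hat\psi_m(z_k,r_+,\cdot)=0\quad\mbox{for all }k>|s| .
\]
The function $e^{v_0z}\hat\psi_m(z,r_+,\cdot)$ is bounded and holomorphic in $\Re z<0$. Its zeros $z_k$ violate the Blaschke condition, since $\sum_k|\Re z_k|/(1+|z_k|^2)=\infty$. So it vanishes identically for each $m$, and $\psi=0$ on the event horizon.

We now apply the energy estimate backward in $\{0\leq t\leq v_0,\ r\geq r_+\}$. The Cauchy data vanish at $t=v_0$. The flux through the null boundary $\{r=r_+\}$ involves only $\psi$ and its tangential derivatives, so it vanishes too. Gronwall's inequality gives $\psi^0=\psi^1=0$, a contradiction.
\end{proof}

Together with Sections \ref{sec:tail} and \ref{sec:ch}, this removes every condition on the data other than their support.

\begin{corollary}
Let $a/M\notin\mathcal X$, and consider smooth data compactly supported in $\{r>r_+\}$. If the data are nonzero, the solution has a power-law tail in the sense of Theorem \ref{thm:tail}, and is singular at the Cauchy horizon in the sense of Theorem \ref{thm:ch} and, for $s=2$, of Theorem \ref{thm:metric}. Moreover, two such solutions whose difference on the event horizon is $O(v^{-k})$ for every $k$ have the same initial data.
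\end{corollary}

\begin{remark}
The set $\mathcal X$ plays no role in Sections \ref{sec:tail} and \ref{sec:ch}, whose results hold for all $0<a<M$. We expect Theorem \ref{thm:outside} to hold for $a/M\in\mathcal X$ as well, but have not proved it. The proof applies whenever, for each $m$, the integers $k$ for which the two spectra are disjoint satisfy $\sum1/k=\infty$.
\end{remark}

\end{document}
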